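\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,xspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tO}{\tilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{{\sf OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\preserver}{\textsc{Pairwise Distance Preserver}\xspace}
\newcommand{\pairwise}{\textsc{Pairwise Spanner}\xspace}
\newcommand{\DSF}{\textsc{Directed Steiner Forest}\xspace}

\title{Pairwise Spanners and Directed Steiner Forest:\\ Better Approximations and a Nearly Tight Integrality Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chlamt\'a\v{c}, Dinitz, Kortsarz and Laekhanukit gave $O(n^{3/5+\eps})$-approximations for pairwise spanners, distance preservers, and Directed Steiner Forest with uniform costs. Abboud and Bodwin improved the last of these to $O(n^{4/7+\eps})$. We give an $\tO(\sqrt n)$-approximation for all three problems, which matches the best ratio known for directed spanners in which every pair is a demand. The algorithm rounds the standard flow LP and meets every distance bound exactly. We also prove that this LP has integrality gap $n^{1/2-o(1)}$ for all three problems, so no rounding of it achieves a better exponent.

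For Directed Steiner Forest with general costs, we show that the gap of the flow LP is at least $n^{4/7-o(1)}$, and we give a combinatorial $O(n^{23/35+\eps})$-approximation. This improves the $O(n^{2/3+\eps})$ bound of Berman et al.~[ICALP '11].
\end{abstract}

\section{Introduction}

A \emph{spanner} of a graph is a subgraph which approximates its distances. In the associated optimization problem, the input is a graph and a stretch bound, and the goal is a spanner with as few edges as possible. For directed graphs the best known approximation ratio is $\tO(\sqrt n)$, due to Berman et al.~\cite{BBMRY13}. Their algorithm buys about $\sqrt n$ shortest-path trees. It can afford them because a spanner of a connected graph has at least $n-1$ edges.

When only certain pairs of vertices matter, the optimum may be much smaller than one such tree. Chlamt\'a\v{c}, Dinitz, Kortsarz and Laekhanukit~\cite{CDKL} used junction trees to obtain the ratio $O(n^{3/5+\eps})$ in this setting. We show that pairwise demands admit the same $\tO(\sqrt n)$ ratio as the all-pairs problem, and that this is the limit of the standard relaxation. We also improve the ratio for pairwise connectivity with arbitrary edge costs.

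\subsection{Our Results and Techniques}

Graphs are simple and directed, and $n$, the number of vertices, is sufficiently large. Instances are feasible, and the two ends of a demand pair are distinct. Our algorithms are randomized and succeed with high probability.

\begin{definition}
An instance of \pairwise consists of a graph $G=(V,E)$ with edge lengths $\ell(e)$, demand pairs $P\subseteq V\times V$, and a bound $D(s,t)$ for each $(s,t)\in P$. Lengths and bounds are nonnegative integers, at most polynomial in $n$. A solution is a subgraph $H$ with $d_H(s,t)\le D(s,t)$ for every demand, and its cost is $|E(H)|$. In \preserver we have $D(s,t)=d_G(s,t)$, and we allow arbitrary nonnegative lengths.
\end{definition}

\begin{definition}
An instance of \DSF consists of a graph with edge costs $c(e)\ge0$ and demand pairs $P$. A solution is an edge set containing an $s$--$t$ path for every $(s,t)\in P$, and its total cost is to be minimized. The costs are \emph{uniform} if they are all equal.
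\end{definition}

\DSF with uniform costs is the case of \pairwise with unit lengths and $D\equiv n$. Our main result is the following.

\begin{theorem}\label{thm:main}
There is a polynomial-time $O(\sqrt n\log^4n)$-approximation for \pairwise, for \preserver, and for \DSF with uniform costs. The guarantee holds relative to the value of the flow LP.
\end{theorem}

The undirected problems follow at the loss of a factor $2$, by replacing each edge with two opposite edges.

Earlier algorithms use randomized rounding of the LP for pairs whose flow lives on few vertices, and route the other pairs through random roots. We observe that the rounding makes partial progress on the latter pairs too. If edges are sampled at $\alpha$ times their LP values, then for each unsatisfied pair there is a number $q$ such that roughly $\alpha q$ vertices lie on feasible routes with roughly $q$ edges still missing. Hence $n/(\alpha q)$ roots suffice, and each of them pays about $q$ per terminal. The unknown $q$ cancels, and $\alpha\approx\sqrt n$ balances the two costs. The technical work lies in bounding the number of missing edges without making the route any longer.

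For general costs we use a different algorithm.

\begin{theorem}\label{thm:dsf}
For every constant $\eps>0$, \DSF with general costs has a polynomial-time $O(n^{23/35+\eps})$-approximation.
\end{theorem}

Here $23/35=2/3-1/105$. We greedily enlarge the sets of vertices that the terminals can reach. If this process stalls without finding a good partial solution, then some edge of the optimum points to a small set of vertices, which we call hubs, that meets many of the optimum's paths. A second greedy process then connects many pairs through these hubs.

Our last result bounds what the flow LP can achieve.

\begin{theorem}\label{thm:gap}
For each of the three problems in Theorem~\ref{thm:main}, the flow LP has integrality gap at least $n^{1/2-o(1)}$, even on layered acyclic graphs with unit lengths. For \DSF with costs in $\{0,1\}$, its gap is at least $n^{4/7-o(1)}$.
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:gap} determine the gap for uniform costs up to a factor $n^{o(1)}$. They do not show that the exponent $1/2$ is optimal among all polynomial-time algorithms. We also do not obtain an $O(n^{1/2+\eps})$-approximation for general costs. Theorem~\ref{thm:gap} shows that such a guarantee cannot hold relative to the flow LP.

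\subsection{Related Work}

For \DSF with $k$ demands, Chekuri et al.~\cite{CEGS11} gave an $O(k^{1/2+\eps})$-approximation. In terms of $n$, Feldman, Kortsarz and Nutov~\cite{FKN12} obtained $O(n^{4/5+\eps})$, and Berman et al.~\cite{BBMRY13} obtained $O(n^{2/3+\eps})$. For uniform costs, Abboud and Bodwin~\cite{AB24} improved the bound of~\cite{CDKL} to $O(n^{4/7+\eps})$. Recent papers~\cite{CJ26,HLMT26} list the exponents $2/3$ and $4/7$ as the best known. For pairwise spanners and preservers we know of no previous improvement on the exponent $3/5$; online and weighted variants are studied in~\cite{GLQ21,GKL23}. All of these problems have Label Cover hardness (see~\cite{DoK99,CDKL,HLMT26}).

Dinitz and Krauthgamer~\cite{DK11} introduced the flow LP for spanners. They proved a gap of $\Omega(n^{1/3-\eps})$ for directed spanners, which are a special case of \pairwise. Other polynomial gaps for directed Steiner problems appear in~\cite{LL22,BHT23}.

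We build on several known ideas. Combining LP rounding with random roots is the framework of~\cite{FKN12,DK11,BBMRY13}, and charging each root to the number of terminals is from~\cite{CDKL}. Claim~\ref{clm:vertex} is in the spirit of the sampling lemma of~\cite{KKT95}, and adding a cost penalty to lengths is standard in bicriteria network design~\cite{MRSRRH98}. Guessing one element of the optimum to shorten a list of candidates is familiar from Densest $k$-Subgraph~\cite{BCCFV10}. Our gap instance uses convexity to force unique paths, following Behrend~\cite{Beh46} and Hesse~\cite{Hes03}, and uses random matchings as in~\cite{CHK11,DK11}. Its analysis combines multiplicative weights with a fingerprint argument in the style of~\cite{KW82}.

\section{An $\tO(\sqrt n)$-approximation for \pairwise}\label{sec:pairwise}

This section proves Theorem~\ref{thm:main}, assuming one lemma whose proof is in Section~\ref{sec:sampling}. Let $\mathcal P_{s,t}$ be the set of simple $s$--$t$ paths of length at most $D(s,t)$. The \emph{flow LP} is
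\begin{align*}
\min\quad&\textstyle\sum_{e\in E}x_e\\
\text{s.t.}\quad&\textstyle\sum_{\pi\in\mathcal P_{s,t}}f_\pi=1&&\forall (s,t)\in P\\
&\textstyle\sum_{\pi\in\mathcal P_{s,t}:\,e\in\pi}f_\pi\le x_e&&\forall (s,t)\in P,\ e\in E\\
&x,f\ge0.
\end{align*}
For \DSF all paths are allowed, and the objective is $\sum_e c(e)x_e$.

Let $D_{\max}$ be the largest distance bound. The LP can be solved in polynomial time by writing each flow on $V\times\{0,\dots,D_{\max}\}$, where the second coordinate records the length used so far. Fix an optimal solution $(x,f)$, of value $\LP\le\opt$. Each source has outgoing capacity at least $1$ and each sink has incoming capacity at least $1$. So there are at most $2\LP$ terminals.

For $W\subseteq E$, let $d_W^j(u,v)$ be the minimum length of a $u$--$v$ walk that has at most $j$ edges outside $W$. Such a walk can be found by a shortest-path computation on $V\times\{0,\dots,j\}$. Let $K=O(\log n)$ be the least positive integer with $2^{K-1}>D_{\max}$, and set
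\[
Q=\{1,2,4,\dots,2^{\lceil\log_2n\rceil}\},\qquad \alpha=\sqrt n\log^3n,\qquad \eta=(K|Q|+1)\cdot\frac{5\ln n}{\alpha}=O(1/\sqrt n).
\]

\paragraph{Algorithm 1:}
\begin{itemize}
\item Sample independent sets $W_1,\dots,W_K$, each containing every edge $e$ independently with probability $\min\{1,\alpha x_e\}$. Buy $W=W_1\cup\dots\cup W_K$.
\item For every $q\in Q$, sample a set $R_q$ containing every vertex independently with probability $\min\{1,20\eta|Q|\ln n/q\}$.
\item For every $q\in Q$, root $r\in R_q$ and terminal $u$, buy walks attaining $d_W^{2qK}(u,r)$ and $d_W^{2qK}(r,u)$, when they exist.
\end{itemize}

The analysis rests on the following property of $W$.

\begin{lemma}[Sampling lemma]\label{lem:sampling}
Fix $s\in V$. With probability at least $1-n^{-3}$, there is a set $X_s\subseteq E$ with the following properties.
\begin{enumerate}
\item For every vertex $v$, the edges of $X_s$ entering $v$ have total $x$-value at most $\eta$.
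\item Let $q\in Q\cup\{0\}$. If an $s$--$v$ path $\pi$ has length at most $D_{\max}$ and has at most $q$ edges in $X_s$, then $d_W^{2qK}(s,v)\le\ell(\pi)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:alg1}
Algorithm 1 satisfies all demands with high probability, and buys $O(\sqrt n\log^4n)\cdot\LP$ edges in expectation.
\end{lemma}
\begin{proof}
We have $\E|W|\le K\alpha\LP$. A root in $R_q$ adds at most $4qK$ edges per terminal, so the expected cost of the last step is at most
\[
\sum_{q\in Q}\frac{20n\eta|Q|\ln n}{q}\cdot 4qK\cdot2\LP=O(n\eta\log^4n)\cdot\LP .
\]
Both quantities are $O(\sqrt n\log^4n)\cdot\LP$.

With high probability, Lemma~\ref{lem:sampling} gives a set $X_s$ for every $s$. Applied to the reversed graph, it gives a set $Y_t$ for every $t$, with the corresponding properties for edges leaving a vertex and for paths into $t$. Condition on such a $W$ and fix a demand $(s,t)$. For $\pi\in\mathcal P_{s,t}$, let $\nu(\pi)<n$ be the number of its edges in $X_s\cup Y_t$. If $\nu(\pi)=0$ for some $\pi$, then $W$ already satisfies the demand, by property~2.

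Otherwise there is a $q\in Q$ such that the paths with $q/2<\nu(\pi)\le q$ carry at least $1/|Q|$ units of flow. Let $U$ be the set of vertices on these paths. Summing over these paths, the capacity constraints and property~1 give
\[
\frac q{2|Q|}\le\sum_\pi f_\pi\,\nu(\pi)\le\sum_{e\in(X_s\cup Y_t)\cap(U\times U)}x_e\le2\eta|U|.
\]
Thus $|U|\ge q/(4\eta|Q|)$, and $R_q$ misses $U$ with probability at most $n^{-5}$. Any $r\in R_q\cap U$ lies on one of these paths $\pi$. Property~2, applied to the parts of $\pi$ before and after $r$, gives
\[
d_W^{2qK}(s,r)+d_W^{2qK}(r,t)\le\ell(\pi)\le D(s,t).
\]
So the demand is satisfied. A union bound over the demands completes the proof.
\end{proof}

Repeating Algorithm 1 and keeping the smallest feasible output proves Theorem~\ref{thm:main} for polynomially bounded lengths.

It remains to treat preservers with arbitrary lengths. There the LP consists of ordinary flows in shortest-path subgraphs, and we run Algorithm 1 with $K=1$. To obtain $X_s$, apply Lemma~\ref{lem:sampling} with $D_{\max}=0$ and with auxiliary lengths: an edge $(u,v)$ has auxiliary length $0$ if $d_G(s,u)+\ell(u,v)=d_G(s,v)$, and $1$ otherwise. A walk from $s$ is shortest exactly when its auxiliary length is $0$. So property~2 holds for all shortest paths from $s$, with the original lengths. The sets $Y_t$ are obtained symmetrically, and the proof of Lemma~\ref{lem:alg1} is unchanged.

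\section{The Sampling Lemma}\label{sec:sampling}

A natural attempt at Lemma~\ref{lem:sampling} is to penalize unsampled edges and take shortest paths from $s$. This does not control the length and the number of unsampled edges separately, since a very short path can afford many penalties. We prevent this by forbidding a walk to arrive anywhere too early.

\subsection{Walks with release times}

Fix $s$, a sample $W_i$, a penalty $\lambda\in(0,\infty]$, and \emph{release times} $b:V\to\mathbb R$ with $b(s)\le0$. A walk leaves $s$ at time $0$. Traversing $e$ takes time $\ell(e)$ if $e\in W_i$, and $\ell(e)+\lambda$ otherwise. If the walk would reach a vertex $v$ before time $b(v)$, its arrival is delayed to $b(v)$.

Let $\phi(v)\in[0,\infty]$ be the earliest possible arrival time at $v$. Time does not decrease along a walk, and arriving earlier never hurts. So $\phi(s)=0$, finite values are attained by simple paths, and every edge $e=(u,v)$ satisfies
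\begin{equation}\label{eq:relax}
\phi(v)\le\max\{b(v),\ \phi(u)+\ell(e)+\lambda\}.
\end{equation}
Call $e$ \emph{exceptional} if the term $\lambda$ is needed here, that is, if $\phi(v)>\max\{b(v),\phi(u)+\ell(e)\}$. No edge of $W_i$ is exceptional.

\begin{claim}\label{clm:vertex}
Suppose that $b$ and $\lambda$ are independent of $W_i$, and fix $v$. With probability at least $1-n^{-5}$, the exceptional edges entering $v$ have total $x$-value at most $5\ln n/\alpha$.
\end{claim}
\begin{proof}
No exceptional edge enters $s$, so let $v\ne s$. Condition on $b$, on $\lambda$, and on the sampling of all edges that do not enter $v$. This determines the earliest arrival times $\phi'$ in $G-v$. Sort the edges $e=(u,v)$ by increasing value of
\[
\kappa(e)=\max\{b(v),\ \phi'(u)+\ell(e)\}.
\]
If $e\in W_i$, then $\kappa(e)\ge\phi(v)$. If $e$ is exceptional, then $\phi(u)<\phi(v)$, so an earliest walk to $u$ avoids $v$. In that case $\phi'(u)=\phi(u)$, and hence $\kappa(e)<\phi(v)$.

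Thus all exceptional edges precede all sampled edges in this fixed order. If the claimed bound fails, the shortest prefix of $x$-value more than $5\ln n/\alpha$ contains no sampled edge. An edge is unsampled with probability at most $\exp(-\alpha x_e)$, so this has probability at most $n^{-5}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sampling}}

For $q=0$, use the sample $W_1$ with $\lambda=\infty$ and $b\equiv0$. Then $\phi$ is the distance from $s$ in $W_1$. An $s$--$v$ path $\pi$ with no exceptional edge has $\phi(v)\le\ell(\pi)$, by induction along the path.

Now fix $q\in Q$. For $0\le i\le K$, let $\Delta_i=2^{K-1-i}$ and
\[
g_i(v)=\min\big\{\Delta_0,\ d^{\,2qi}_{W_1\cup\dots\cup W_i}(s,v)\big\}.
\]
In round $i\ge1$, use the sample $W_i$ with
\[
b(v)=g_{i-1}(v)-\Delta_{i-1}\qquad\text{and}\qquad\lambda=\Delta_{i-1}/(2q),
\]
and let $\phi_i$ be the resulting arrival times. These parameters depend only on earlier samples.

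Let $X_s$ consist of the edges that are exceptional in at least one of the $K|Q|+1$ settings just defined. Property~1 follows from Claim~\ref{clm:vertex} and a union bound. For property~2 with $q\in Q$, we first show that arrival times can be matched using few unsampled edges.

\begin{claim}\label{clm:realize}
For every $i\ge1$ and every $v$, we have $g_i(v)\le\phi_i(v)$.
\end{claim}
\begin{proof}
Assume $\phi_i(v)<\infty$ and take an earliest walk to $v$. Its length is at most $\phi_i(v)$, so we are done if it has at most $2q$ edges outside $W_i$. Otherwise take a suffix $\omega$ with exactly $2q$ such edges, starting at some vertex $u$. The walk is at $u$ no earlier than $b(u)$. Therefore
\[
\phi_i(v)\ge b(u)+\ell(\omega)+2q\lambda=g_{i-1}(u)+\ell(\omega)\ge g_i(v).
\]
The last inequality is trivial if $g_{i-1}(u)=\Delta_0$. If not, append $\omega$ to a walk attaining $g_{i-1}(u)$.
\end{proof}

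Let $\pi$ be as in property~2, and let $\ell_\pi(u)$ be the length of its prefix ending at $u$. We show by induction on $i$ that
\[
g_i(u)\le\ell_\pi(u)+\Delta_i\qquad\text{for all }u\in\pi .
\]
This is clear for $i=0$. If it holds for $i-1$, then the release times of round $i$ satisfy $b(u)\le\ell_\pi(u)$ on $\pi$. Follow $\pi$ from $s$, using~\eqref{eq:relax} on its at most $q$ exceptional edges, and the same inequality without $\lambda$ on its other edges. This gives $\phi_i(u)\le\ell_\pi(u)+q\lambda=\ell_\pi(u)+\Delta_i$. Claim~\ref{clm:realize} completes the induction.

Since $\Delta_K=1/2$ and lengths are integers, the last vertex $v$ of $\pi$ has $g_K(v)\le\ell(\pi)<\Delta_0$. Hence $d_W^{2qK}(s,v)=g_K(v)\le\ell(\pi)$. \qed

\section{Directed Steiner Forest with general costs}\label{sec:dsf}

We now prove Theorem~\ref{thm:dsf}. The parameters of this section are independent of those above. The \emph{density} of an edge set is its cost divided by the number of demands it connects. Let $k=|P|$, assume $\opt>0$, and let $\tau\ge\opt$ be given. Set
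\[
\alpha=n^{23/35},\qquad\Gamma=n^2/\alpha^3=n^{1/35},\qquad\theta=\alpha\tau/k,\qquad L=2\tau/\alpha .
\]

\begin{lemma}\label{lem:density}
An edge set of density $O(n^\eps\theta)$ can be found in polynomial time.
\end{lemma}

This implies the theorem. Indeed, $\opt$ lies between $1$ and $k$ times the largest cost of connecting a single demand, so trying $O(\log n)$ values includes a $\tau\in[\opt,2\opt]$. We buy the set of smallest density found, remove the demands it connects, and repeat. As in the greedy algorithm for set cover, this loses a factor $O(\log n)$, which is absorbed by adjusting $\eps$.

Some of our procedures produce a random edge set that connects $N$ demands, with $\E N\ge n^{-O(1)}$ and expected cost at most $\rho\,\E N$. This is enough. The variable $N-\mathrm{cost}/(2\rho)$ is at most $k$ and has mean at least $\E N/2$, so it is positive with probability at least $\E N/(2k)$. Polynomially many repetitions therefore give density at most $2\rho$.

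\subsection{Useful facts from previous work}

A \emph{junction tree} consists of an in-arborescence and an out-arborescence with a common root.

\begin{lemma}[\cite{CEGS11}]\label{lem:cegs}
For every constant $\eps>0$, one can find in polynomial time an edge set whose density is at most $O(k^{\eps})$ times the minimum density of a junction tree.
\end{lemma}

Since $k\le n^2$, this proves Lemma~\ref{lem:density} unless the following holds. We assume it from now on.
\begin{equation}\label{eq:junction}
\text{For every vertex $r$, every edge set $F$ connects at most $c(F)/\theta$ demands through $r$.}
\end{equation}

We use two standard consequences (compare~\cite{FKN12,BBMRY13}). Fix an optimal solution $H^*$, and a simple path $\pi_p$ in it for each demand $p$. By~\eqref{eq:junction}, each edge lies on at most $k/\alpha$ of these paths, so $\sum_pc(\pi_p)\le\tau k/\alpha$. Call $p$ \emph{short} if $c(\pi_p)\le L$. Then at least $k/2$ demands are short.

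Write $u\leadsto v$ if $G$ has a (possibly empty) $u$--$v$ path of cost at most $L$. We fix one such path and call it the \emph{link} from $u$ to $v$. Let $P_w=\{(s,t)\in P\mid s\leadsto w\leadsto t\}$. Applying~\eqref{eq:junction} to all links into and out of $w$ gives
\begin{equation}\label{eq:Pw}
|P_w|\le2nL/\theta=4nk/\alpha^2 .
\end{equation}

Let $k'=k/(1024\Gamma^2)$. A \emph{hub set} is a set of at most $\alpha$ vertices that meets $\pi_p$ for at least $k'$ short demands $p$. Lemma~\ref{lem:density} follows from the next two lemmas, by running the second on every set produced by the first.

\begin{lemma}\label{lem:find}
In polynomial time we can find a list of edge sets and a list of vertex sets, such that one of the edge sets has density $O(\theta)$ or one of the vertex sets is a hub set.
\end{lemma}

\begin{lemma}\label{lem:use}
Given a hub set, we can find an edge set of density $O(\theta)$ in polynomial time.
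\end{lemma}

\subsection{Finding a hub set}

Let $c_0=\tau/(\alpha\Gamma)=\tau\alpha^2/n^2$. An edge is \emph{cheap} if it costs at most $c_0$, and \emph{expensive} otherwise. We maintain an edge set $W$ that contains all cheap edges, and a vertex set $T_v$ for each vertex $v$. Cheap edges will be paid for only when they are used.

For $p=(s,t)$, let $A_p$ be the set of vertices reachable from $s$ in $W$, and let $B_p$ be the set of vertices that reach $t$ in $W$. Let $N_p(v)=\{w\in B_p\mid v\leadsto w\}$. We measure the usefulness of $v$ as a root for $p$ by
\[
\psi_p(v)=\begin{cases}0&\text{if }v\notin A_p,\\ 1&\text{if }v\in A_p\text{ and }T_v\cap N_p(v)\ne\emptyset,\\ \min\{1,|N_p(v)|/\Gamma\}&\text{otherwise.}\end{cases}
\]
Define the potentials
\[
\Phi_p=\min\Big\{\alpha,\ |A_p\cap B_p|+\sum_v\psi_p(v)\Big\}\qquad\text{and}\qquad\Phi=\sum_p\Phi_p\le k\alpha .
\]
None of these quantities decreases when $W$ or a set $T_v$ grows. Let $\sigma=k/(16\tau)$ and $\mu=k/\alpha^2$.

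\paragraph{Algorithm 2:}
\begin{itemize}
\item Let $W$ be the set of cheap edges, and let every $T_v$ be empty.
\item A \emph{trial} of an edge $e=(u,v)\notin W$ adds $e$ to $W$. Then, as long as adding some vertex to $T_v$ raises $\Phi$ by at least $\mu$, it adds such a vertex. The trial is kept if it raises $\Phi$ by at least $\sigma c(e)$ in total, and is undone otherwise.
\item Stop when the trial of every edge outside $W$ fails in the current state.
\end{itemize}

From now on the notation refers to the final state. Since $\Phi\le k\alpha$, the expensive edges of $W$ cost at most $k\alpha/\sigma=16\alpha\tau$, and $\sum_v|T_v|\le k\alpha/\mu=\alpha^3$. Call $p$ \emph{saturated} if $\Phi_p>\alpha-1$.

For $e=(u,v)\notin W$, let $\gamma_e(p)\ge0$ be the increase of $\Phi_p$ in the final, failed trial of $e$. Then $\sum_p\gamma_e(p)<\sigma c(e)$. Let $C_e$ be the set of unsaturated demands $p$ with $u\in A_p$, $v\notin A_p$ and $\gamma_e(p)<1/2$. Let $m_e(w)$ be the number of $p\in C_e$ with $w\in N_p(v)$.

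\begin{claim}\label{clm:lists}
For every $e\notin W$, we have $\sum_wm_e(w)\le\Gamma\sigma c(e)$, and $m_e(w)\le2\mu$ for all $w$.
\end{claim}
\begin{proof}
Let $p\in C_e$. Before the trial, $\psi_p(v)=0$. After it, $v\in A_p$ and $\Phi_p<\alpha-1/2$, so the cap on $\Phi_p$ is not reached. Thus the new value of $\psi_p(v)$ is at most $\gamma_e(p)<1/2$. This forces $|N_p(v)|\le\Gamma\gamma_e(p)$, and summing over $p$ gives the first bound.

Moreover, adding any $w\in N_p(v)$ to $T_v$ at the end of the trial would raise $\Phi_p$ by at least $1/2$. No such addition raises $\Phi$ by $\mu$, which gives the second bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:find}]
We give three constructions. None of them uses $H^*$, and we output the results of all three.

\medskip\noindent\textbf{Case 1}: at least $k/8$ demands are saturated.

Buy the expensive edges of $W$. Make each vertex a root independently with probability $1/\alpha$. Each root $v$ independently samples a vertex set $T'_v$ at rate $1/\Gamma$, and buys its existing links to $T_v\cup T'_v$. It also buys an in-arborescence spanning the vertices that reach $v$ in $W$, and an out-arborescence spanning the vertices reachable from $v$ using $W$ and these links. The only edges of these arborescences not yet paid for are at most $2n$ cheap ones. The expected cost is at most
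\[
16\alpha\tau+\frac L\alpha\Big(\alpha^3+\frac{n^2}\Gamma\Big)+\frac{2n^2c_0}\alpha=22\alpha\tau .
\]
A root $v\in A_p\cap B_p$ always connects $p$. Any root $v$ connects $p$ with probability at least $\psi_p(v)/2$, because $1-(1-1/\Gamma)^j\ge\frac12\min\{1,j/\Gamma\}$. By independence over $v$, the demand $p$ is connected with probability at least $1-\exp(-\Phi_p/(3\alpha))$. So $\Omega(k)$ demands are connected in expectation, and we obtain density $O(\theta)$.

\medskip
Suppose Case 1 does not hold. Call $p$ \emph{typical} if it is short and unsaturated, and $\gamma_e(p)<1/2$ for all $e\in H^*\setminus W$. The last condition excludes at most $2\sigma\tau=k/8$ demands. So at least $k/4$ demands are typical.

\medskip\noindent\textbf{Case 2}: at least $k/8$ typical demands have all vertices of $\pi_p$ in $A_p$.

For these demands, $\pi_p$ also lies in $B_p$. Otherwise it has an edge $e=(y,z)$ with $y\notin B_p$ and $z\in B_p$. Then $e\notin W$, and its trial adds $y$ to $A_p\cap B_p$, which gives $\gamma_e(p)\ge1$.

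Keep the sets $A_p\cap B_p$ fixed, and grow a new edge set $F$ from $\emptyset$. Its potential is the number of pairs $(p,v)$ such that $p$ is unsaturated, $v\in A_p\cap B_p$, and $F$ connects the source of $p$ to $v$. Add an edge $e$ whenever it raises this potential by at least $\sigma c(e)$. The potential is at most $k\alpha$, so $c(F)\le16\alpha\tau$.

At the end, each unconnected demand of this case has an edge in $\pi_p\setminus F$ that would raise its part of the potential. So there are at most $\sigma\tau=k/16$ of them. Thus $F$ connects at least $k/16$ demands, and has density $O(\theta)$.

\medskip\noindent\textbf{Case 3}: at least $k/8$ typical demands have an edge $e_p\in\pi_p$ leaving $A_p$.

Consider only these demands. The edge $e_p$ is not in $W$, so it is expensive, and $p\in C_{e_p}$. Let $w_p$ be the head of the last expensive edge of $\pi_p$. The rest of the path is cheap, so $w_p\in B_p$. As $p$ is short, $w_p\in N_p(v)$, where $v$ is the head of $e_p$.

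The solution $H^*$ has at most $\alpha\Gamma$ expensive edges, so $w_p$ takes at most $\alpha\Gamma$ values. Call a vertex \emph{busy} if it equals $w_p$ for at least $k/(16\alpha\Gamma)$ demands. At least $k/16=\sigma\tau$ demands have a busy $w_p$. Hence some $e^*\in H^*\setminus W$ equals $e_p$ for at least $\sigma c(e^*)$ of them. It follows that
\[
\sum_{w\text{ busy}}m_{e^*}(w)\ge\sigma c(e^*).
\]

For every $e\notin W$, output a set $S_e$ that contains each $w$ independently with probability
\[
\frac{m_e(w)}{2\mu}\cdot\frac{c_0}{c(e)} .
\]
By Claim~\ref{clm:lists}, this is at most $1$, and $\E|S_e|\le\Gamma\sigma c_0/(2\mu)=\alpha/32$. The expected number of busy vertices in $S_{e^*}$ is at least $\alpha/(32\Gamma)$, which is polynomially large. By Chernoff bounds, with high probability $|S_{e^*}|\le\alpha$ and $S_{e^*}$ has at least $\alpha/(64\Gamma)$ busy vertices. It then meets $\pi_p$ for at least $\frac{\alpha}{64\Gamma}\cdot\frac k{16\alpha\Gamma}=k'$ short demands.
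\end{proof}

\subsection{Connecting demands through a hub set}

Let $S$ be a hub set and let $b=\lceil n^{1/5}\rceil$. We grow an edge set $F$ from $\emptyset$, paying for every edge. In this subsection $A_p$ and $B_p$ are defined with respect to $F$. At the end we will buy links between $S$ and randomly chosen vertices.

To track the ways in which those links could connect $p$, we maintain a bipartite graph $M_p$, which initially has no edges. Each side consists of a copy of $V$ and $2b^2$ dummy vertices. A left vertex $y$ and a right vertex $z$ are \emph{compatible} for $p$ if one of the following holds:
\begin{itemize}
\item $y\in A_p$, $z\in B_p$, and $y\leadsto w\leadsto z$ for some $w\in S$;
\item $y$ is a dummy, $z\in B_p$, and $w\leadsto z$ for some $w\in S\cap A_p$;
\item $z$ is a dummy, $y\in A_p$, and $y\leadsto w$ for some $w\in S\cap B_p$.
\end{itemize}
Compatibility persists as $F$ grows. We view $A_p$ as lying on the left side and $B_p$ on the right. A vertex is \emph{full} if it has degree $b^2$ in $M_p$. Write $|M_p|$ for the number of edges of $M_p$.

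An edge $e\notin F$ \emph{helps} $p$ if $|M_p|<b^4$ and adding $e$ to $F$ has one of the following effects.
\begin{enumerate}
\item[(a)] A vertex joins $A_p$ or $B_p$, and is then compatible with at least $b$ non-full vertices of the other side.
\item[(b)] A vertex $y$ joins $A_p$, and there is a $w\in S$ with $p\in P_w$ and $y\leadsto w$, such that previously fewer than $b$ non-full vertices of $A_p$ had a link to $w$.
\end{enumerate}

\paragraph{Algorithm 3:}
\begin{itemize}
\item As long as some $e\notin F$ helps at least $c(e)k'/(2\tau)$ demands, add it to $F$. For each demand helped through (a), take one such new vertex and join it in $M_p$ to exactly $b$ compatible non-full vertices.
\item Sample each vertex of the left and right sides independently with probability $1/b^2$, using the same sample for all demands.
\item Buy $F$, all links from sampled left vertices to $S$, and all links from $S$ to sampled right vertices. Dummies have no links.
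\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:use}]
Throughout the algorithm, $M_p$ has maximum degree at most $b^2$ and at most $b^4$ edges. So each side has at most $b^2$ full vertices, and at least $b^2$ non-full dummies. Let $m=\sum_p|M_p|/b^4$ at the end.

\emph{Cost.} There are $mb^3$ helps of type (a). For every other help, charge its new vertex $y$ to the pair $(p,w)$ from (b). A vertex is charged at most once for each $p$. At most $b$ of the vertices charged to $(p,w)$ stay non-full to the end, and there are at most $mb^2$ full left vertices over all $p$. By~\eqref{eq:Pw}, the number of pairs $(p,w)$ with $w\in S$ and $p\in P_w$ is at most
\[
4nk/\alpha=4096\,k'\Gamma^2n/\alpha=4096\,k'n^{2/5}\le4096\,k'b^2 .
\]
Hence there are $O(b^3(k'+m))$ helps in total, and $c(F)=O(b^3\tau(k'+m)/k')$. The links have expected cost at most $2(n/b^2)\alpha L\le4b^3\tau$.

\emph{Progress.} At the end, the edges of $H^*\setminus F$ together help at most $k'/2$ demands. So at least $k'/2$ short demands $p$ have a vertex $w\in S$ on $\pi_p$ and are helped by none of these edges. We claim that each such $p$ is connected by $F$ or has $|M_p|=b^4$.

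Suppose not. If $w\notin A_p$, some edge of $\pi_p\setminus F$ would add to $A_p$ a vertex $y$ with $y\leadsto w$. If $w\notin B_p$, some edge of $\pi_p\setminus F$ would add to $B_p$ a vertex $z$ with $w\leadsto z$. At least one of these holds, as $p$ is not connected.
\begin{itemize}
\item If exactly one holds, the new vertex is compatible with all dummies on the other side, so (a) applies.
\item If both hold and fewer than $b$ non-full vertices of $A_p$ have a link to $w$, then (b) applies to $y$.
\item Otherwise $z$ is compatible with at least $b$ non-full vertices of $A_p$, so (a) applies.
\end{itemize}
In each case an edge of $H^*\setminus F$ helps $p$, a contradiction.

\emph{Connected demands.} Let $Z$ count the edges of $M_p$ with both ends sampled. If $Z>0$, the output connects $p$. We have $\E Z=|M_p|/b^4\le1$, and the degree bound gives $\E Z^2\le\E Z\,(1+2+\E Z)\le4\E Z$. Therefore
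\[
\Pr[Z>0]\ge(\E Z)^2/\E Z^2\ge|M_p|/(4b^4)
\]
whenever $M_p$ has an edge. The expected number of connected demands is thus at least $\max\{m/4,k'/8\}=\Omega(k'+m)$. We obtain density
\[
O(b^3\tau/k')=O(n^{3/5}\Gamma^2\tau/k)=O(n^{23/35}\tau/k)=O(\theta).\qedhere
\]
\end{proof}

\section{Integrality Gaps for the Flow LP}\label{sec:gap}

We now prove Theorem~\ref{thm:gap}, again with fresh parameters. We start from a graph with about $\beta$ edges that contains $\beta^2$ unique paths, and replace each vertex by $\beta$ copies, joined by random matchings. The LP can spread each demand over the $\beta$ copies of its path. We will show that an integral solution cannot make its paths overlap much.

\subsection{The Construction}

Let $h$ be a large integer, and let $C=2^h$, $I=\{0,\dots,C-1\}^h$ and $\beta=|I|=2^{h^2}$. For an integer $r\le h^{O(1)}$, the \emph{base graph} $G_0$ has the vertices $(i,z,g)$ with
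\[
i\in\{0,\dots,hr\},\qquad z\in\{0,\dots,(r+1)C\}^h,\qquad g\in\{0,\dots,(r+2)hC^2\}.
\]
We call $i$ the layer. For each $\xi\in\{0,\dots,C-1\}$ there is an edge from $(i,z,g)$ to $(i+1,z',g+\xi^2)$, if that vertex exists, where $z'$ is obtained by adding $\xi$ to coordinate $1+(i\bmod h)$ of $z$. The graph has $\beta\cdot2^{O(h\log h)}=\beta^{1+o(1)}$ vertices and edges.

A path from the first layer to the last consists of $r$ blocks of $h$ edges, which add vectors $u_1,\dots,u_r\in I$ to $z$. Let $\Delta z$ and $\Delta g$ be its total changes in $z$ and $g$. For every $u\in I$,
\begin{equation}\label{eq:convex}
\sum_{j=1}^r\|u_j-u\|^2=\Delta g-2\langle u,\Delta z\rangle+r\|u\|^2 .
\end{equation}

For $y,u\in I$, the \emph{line} $(y,u)$ is the path from $(0,y,0)$ with $u_1=\dots=u_r=u$. By~\eqref{eq:convex}, it is the only path between its endpoints. There are $k=\beta^2$ lines. The $j$th \emph{checkpoint} of a line is its vertex in layer $hj$, which has $z=y+ju$. Two lines share at most one checkpoint, and each checkpoint lies on at most $\beta$ lines.

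Set $\Lambda=\log_2k=2h^2$ and $r=\Lambda^{13}$. The graph $G$ has the vertices $V(G_0)\times[\beta]$. Each base edge $(v,v')$ gives the edges from $(v,a)$ to $(v',\Pi_v(a))$ for all $a\in[\beta]$. Here $\Pi_v$ is an independent uniformly random permutation of $[\beta]$ if the layer of $v$ is a multiple of $h$, and the identity otherwise.

Finally, for each base vertex in the first layer add a source with edges to all of its copies. For each base vertex in the last layer add a sink with edges from all of its copies. Each line gives a demand between the source and the sink of its endpoints. The paths for this demand are exactly its $\beta$ edge-disjoint \emph{lifts}, one for each starting label $a$. All costs and lengths are $1$.

\subsection{Analysis}

\subsubsection{The fractional solution}

Set $x_e=1/\beta$ on every edge, and send $1/\beta$ units of flow along every lift. This is feasible, so
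\begin{equation}\label{eq:frac}
\LP\le|E(G_0)|+|V(G_0)|=\beta^{1+o(1)} .
\end{equation}

\subsubsection{Integral solutions}

A \emph{$j$-node} is a vertex of $G$ in layer $hj$. \emph{Step $j$}, for $0\le j<r$, leads from the $j$-nodes to the $(j+1)$-nodes and uses the permutations of layer $hj$. Let $\delta=1/(2\Lambda^2)$, and let $d_0$ be the least power of two that is at least $512/\delta^2$.

A \emph{weighting} assigns to each line a probability distribution on its starting labels, and hence on its lifts. The \emph{load} of a node is the total weight of the lifts through it. Given a number $d\in[d_0,\beta]$, call a node \emph{heavy} if its load exceeds $8d/\delta$. For a set $S$ of $(j+1)$-nodes, a lift \emph{passes} $(j,S)$ if its $j$-node is not heavy and its $(j+1)$-node is in $S$.

Step $j$ is \emph{bad} for the weighting if, for some $S$ with $|S|\le k/d$, the lifts passing $(j,S)$ have total weight at least $\delta k/8$.

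\begin{claim}\label{clm:step}
Fix $d$, a weighting, and the permutations of the steps before $j$. Then step $j$ is bad with probability at most $\exp(-\delta^3k/(2^{14}d))$.
\end{claim}
\begin{proof}
Let $Y$ be the maximum passing weight over all $S$ with $|S|\le k/d$. Two distinct lines with the same $(j+1)$st checkpoint have different $j$th checkpoints. So any two of their lifts meet at a $(j+1)$-node with probability $1/\beta$. Each line has fewer than $\beta$ such partners. Hence the squared loads of the $(j+1)$-nodes have expected sum at most $k+k=2k$. By Cauchy--Schwarz, $\E Y\le\sqrt{2k\cdot k/d}\le\delta k/16$.

For a $j$-node $v$, let $a_v$ be its load if it is not heavy, and $0$ if it is heavy. These values are fixed by the conditioning, and $\sum_va_v^2\le8dk/\delta$. Reveal the images of the $j$-nodes under their permutations in order of nonincreasing $a_v$. Two outcomes for $v$ can be coupled by exchanging its image with that of one later node, which changes $Y$ by at most $2a_v$. Azuma's inequality now gives
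\[
\Pr[Y\ge\delta k/8]\le\exp\Big(-\frac{(\delta k/16)^2}{2\cdot32dk/\delta}\Big)=\exp\Big(-\frac{\delta^3k}{2^{14}d}\Big).\qedhere
\]
\end{proof}

There are too many solutions for a direct union bound. Instead we show that a small solution yields a sequence of weightings with a short description and many bad steps.

\begin{lemma}\label{lem:integral}
With probability $1-o(1)$, every choice of one lift per line visits at least $k/(2d_0)$ nodes.
\end{lemma}
\begin{proof}
Suppose that lifts $\pi_p$, one for each line $p$, visit fewer than $k/(2d_0)$ nodes. The \emph{degree} of a node is the number of these lifts through it, and is at most $\beta$. At least $k/2$ of the lifts visit only nodes of degree at least $d_0$.

Along such a lift, $\lfloor\log_2(\text{degree})\rfloor$ takes fewer than $\Lambda$ values, so it cannot decrease in $\Lambda$ consecutive steps. Hence there is a power of two $d\in[d_0,\beta]$ with the following property. For at least $kr/(2\Lambda^2)=\delta kr$ pairs $(p,j)$, the $j$-node of $\pi_p$ has degree less than $2d$ and its $(j+1)$-node has degree at least $d$. Call step $j$ \emph{rich} if it occurs in at least $\delta k/2$ of these pairs. At least $\delta r/2$ steps are rich.

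Let $S_j$ be the set of $(j+1)$-nodes of degree at least $d$, so that $|S_j|\le k/d$. Under any weighting, at most $\delta k/(8d)$ of the $j$-nodes are heavy. Those of degree less than $2d$ carry at most $\delta k/4$ of the lifts $\pi_p$. So in a rich step, at least $\delta k/4$ of the lifts $\pi_p$ pass $(j,S_j)$.

Start with the uniform weighting and go through the steps in order. If step $j$ is rich but not bad for the current weighting, perform an \emph{update}: double the weight of every lift passing $(j,S_j)$, and renormalize each line. The passing lifts have total weight less than $\delta k/8$. Since $\ln(1+x)\le x$, an update raises $\sum_p\ln(\text{weight of }\pi_p)$ by at least
\[
(\delta k/4)\ln2-\delta k/8\ge\delta k/25 .
\]
This sum starts at $-k\ln\beta$ and is never positive. So there are at most $25\Lambda/\delta=50\Lambda^3$ updates. At least $\delta r/2-50\Lambda^3\ge\delta r/4$ steps are therefore bad when they are reached.

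The \emph{record} of this process consists of $d$ and the pairs $(j,S_j)$ of its updates. As $\log n=O(\Lambda)$, there are $\exp(O(\Lambda^4k/d))$ possible records for each $d$. Now fix any possible record before choosing the permutations, and perform the updates that it lists. The weighting in force when step $j$ is reached depends only on the permutations of earlier steps. So Claim~\ref{clm:step} bounds the conditional probability that each step is bad. The probability of at least $\delta r/4$ bad steps is at most
\[
2^r\exp\Big(-\frac{\delta r}4\cdot\frac{\delta^3k}{2^{14}d}\Big)=\exp(-\Omega(\Lambda^5k/d)),
\]
where we used $\delta^4r=\Lambda^5/16$ and $k/d\ge\beta\ge r$. A union bound over all $d$ and all records completes the proof.
\end{proof}

\subsubsection{Putting it Together}

A feasible solution contains a lift of every line, and has an edge entering each node that these lifts visit. By Lemma~\ref{lem:integral}, some choice of permutations has $\opt\ge k/(2d_0)=\beta^{2-o(1)}$. Since $n=\beta^{2+o(1)}$, inequality~\eqref{eq:frac} gives $\opt/\LP\ge n^{1/2-o(1)}$.

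The graph is layered, so every path for a demand is a shortest path. The same instance therefore serves for all three problems. This proves the first part of Theorem~\ref{thm:gap}.

\subsection{General costs}

For the second part we use an inequality of Katz and Tao.

\begin{lemma}[\cite{KT99}]\label{lem:kt}
Let $\mathcal G\subseteq\mathbb Z^h\times\mathbb Z^h$ be finite. Suppose that each of $a$, $a'$, $a+a'$ and $a+2a'$ takes at most $N$ values over $(a,a')\in\mathcal G$. Then $a-a'$ takes at most $N^{7/4}$ values.
\end{lemma}

Take the base graph $G_0$ with $r=6$ and unit costs. For each $u\in I$, add a demand $(s_u,t_u)$ on two new vertices. Add edges of cost $0$ from $s_u$ to $(0,y,2\langle u,y\rangle)$ for all $y\in I$. Add edges of cost $0$ into $t_u$ from all vertices $(6h,z,g)$ with $g=2\langle u,z\rangle-6\|u\|^2$. This graph has $n=\beta^{1+o(1)}$ vertices.

By~\eqref{eq:convex}, the paths for this demand are exactly those with $u_1=\dots=u_6=u$. There is one for each $y\in I$, and they are edge-disjoint. So $x\equiv1/\beta$ is feasible, and $\LP\le|E(G_0)|/\beta=\beta^{o(1)}$.

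Now take a solution of cost $N$. For each $u$, choose a path in it, and let $y_u$ be the starting value of $z$. These paths use at most $N$ vertices in each layer. Apply Lemma~\ref{lem:kt} to the pairs $(a,a')=(y_u,y_u+6u)$. Its hypothesis holds because $a+a'=2(y_u+3u)$ and $a+2a'=3(y_u+4u)$. As $a-a'=-6u$ takes $\beta$ values, we get $N\ge\beta^{4/7}$. The gap is thus at least $n^{4/7-o(1)}$, which completes the proof of Theorem~\ref{thm:gap}.

\end{document}
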